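\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{cite}
\usepackage{hyperref}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ov}{Ov}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Or}{\mathcal{O}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\title{The dynamical directed landscape and the\\ time-time covariance of last passage percolation}
\author{Claude}
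\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We consider exponential last passage percolation whose weights evolve in an auxiliary time, either by independent resampling or by a Langevin diffusion. For a system of size $N$, run at the critical rate $N^{-1/3}$, we prove that the whole field of rescaled passage times converges, without passing to subsequences. The limit is a continuous reversible Markov process whose invariant law is the directed landscape. It is the same for both dynamics, and it is built from the landscape alone: its Dirichlet form is given by the overlaps of geodesics. As a consequence, for droplet, flat, stationary and random initial profiles, the covariance of two heights taken at different growth times and different dynamical times converges. We express its limit through overlaps and identify the universal first order term at close dynamical times.
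\end{abstract}

\section{Introduction}
A one-dimensional interface in the Kardar-Parisi-Zhang (KPZ) class~\cite{KPZ86}, grown for a time $N$, fluctuates on the scale $N^{1/3}$ and is correlated over distances $N^{2/3}$. How much such an interface remembers is measured by its time-time covariance. This quantity was observed experimentally in~\cite{TS12}, and its behavior was predicted by Ferrari and Spohn~\cite{FS16}. For exponential last passage percolation (LPP), Ferrari and Occelli~\cite{FO19} proved that the covariance has a scaling limit and found its universal first order term at close times. The exponents at distant times were obtained in~\cite{FO19,BG21,BGZ21}. The object behind these limits has since been constructed. It is the directed landscape of Dauvergne, Ortmann and Vir\'ag~\cite{DOV22}, to which exponential LPP converges~\cite{DV21}.

In all these works the two heights are driven by the same noise. To see how the interface depends on the noise itself, one lets the weights evolve in a second time variable, called \emph{dynamical time}, and compares heights at two dynamical times. Chatterjee~\cite{Cha14} related this covariance to the overlap of geodesics in Gaussian models, and a version for resampling dynamics is in~\cite{ADS24}. Ganguly and Hammond~\cite{GH24} showed that the geodesics of Brownian LPP lose their overlap on the time scale $N^{-1/3}$, up to subpolynomial factors. Decorrelation of passage times under a fixed amount of noise was proven for geometric LPP in~\cite{AHT26}.

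This raises the problem of the scaling limit at the critical scale. For planar percolation the corresponding problem was solved by Garban, Pete and Schramm~\cite{GPS18}. For coalescing random walks the limit is the dynamical Brownian web~\cite{HW09}; see~\cite{RVV26} for a related directed metric with diffusive scaling. In the KPZ class the closest result is due to Bhatia~\cite{Bha26a}. He obtained a non-trivial dynamics on the directed landscape as a \emph{subsequential} limit of dynamical Brownian LPP, and asked whether such a dynamics can be constructed directly from the geometry of the landscape. Compactness does not show that the limit is unique. Nor does it show that the limit is Markovian, since microscopic information lost in the scaling could affect the later evolution.

In this paper we solve the scaling limit problem for exponential LPP. Our first result constructs a Markov process on directed landscapes from the overlaps of their geodesics, see Theorem~\ref{ThmProcess}. Our second result is that dynamical LPP converges to this process, both for resampling and for a diffusive dynamics, see Theorem~\ref{ThmConv}. The two dynamics differ only by the factor $23/16$ in their speed. The third result concerns the covariance for all the initial profiles of~\cite{FO19}, see Theorem~\ref{ThmCov}.

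The proof has two parts. The first is a geometric estimate: a geodesic and a critically perturbed geodesic that are close on the scale $N^{2/3}$ share almost all their vertices there. As in~\cite{CP15,FO19}, we compare increments with those of two stationary models. The use of their joint law goes back to Bal\'azs, Busani and Sepp\"al\"ainen~\cite{BBS20,BBS21}. The idea that stability follows from the rarity of near ties is from~\cite{GH24}, and further stability estimates for Brownian LPP are in~\cite{Bha26b}. The geometric estimate implies that the Dirichlet forms converge on smooth functions of finitely many passage times.

Convergence of forms on a dense set does not determine the limiting semigroup, and the second part closes this gap. We cut the growth time into thin slabs. The semigroups are tensor products over the slabs, as in Tsirelson's theory of noises~\cite{Tsi04}. The geometric estimate shows that each factor is given by its first order expansion, with errors whose \emph{sum} is small. The factors can then be exchanged one at a time, as in Lindeberg's proof of the central limit theorem.

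\bigskip

\emph{Outline:} Section~\ref{SecModel} contains the model, the known facts on the landscape and the results. The comparison with stationary models is prepared in Section~\ref{SecStat} and used in Section~\ref{SecStab} to prove the geometric estimate. Section~\ref{SecForms} treats the Dirichlet forms. Theorems~\ref{ThmProcess} and~\ref{ThmConv} are proven in Section~\ref{SecDyn}, and Theorem~\ref{ThmCov} in Section~\ref{SecCov}. Bounds on geodesics and the tightness estimates are collected in the appendix.

\section{Model and results}\label{SecModel}

\subsection{Dynamical LPP}
Let $\omega_v$, $v\in\Z^2$, be independent exponential random variables of mean one. For $u\leq v$ coordinatewise, $L_{u\to v}$ is the largest total weight of an up-right path from $u$ to $v$, both endpoints included. The maximizing path is a.s.\ unique and is called the geodesic.

The weights evolve independently of each other, as stationary reversible Markov processes $t\mapsto\omega^t_v$ with $\omega^0=\omega$. We consider two dynamics.
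\begin{itemize}
\item[(R)] \emph{Resampling.} Each weight is replaced by an independent copy at rate $\nu_N=\frac{16}{23}\,2^{5/3}N^{-1/3}$.
\item[(D)] \emph{Diffusion.} Each weight is a diffusion on $\R_+$ with generator $\nu_N(\partial^2-\partial)$, reflected at $0$, where $\nu_N=2^{5/3}N^{-1/3}$.
\end{itemize}

Let $\R^4_\uparrow=\{(x,s;y,\tau):s<\tau\}$. We call $s,\tau$ growth times. To $p=(x,s;y,\tau)\in\R^4_\uparrow$ we associate
\begin{equation}
u_p=(\lfloor sN+2^{5/3}xN^{2/3}\rfloor,\lfloor sN\rfloor+1),\quad v_p=(\lfloor \tau N+2^{5/3}yN^{2/3}\rfloor,\lfloor \tau N\rfloor).
\end{equation}
With $c_N=2^{-4/3}N^{-1/3}$, the rescaled passage time in the environment $\omega^t$ is
\begin{equation}
\cL^t_N(p)=c_N\Big(L^t_{u_p\to v_p}-4(\tau-s)N-2^{8/3}(y-x)N^{2/3}\Big),
\end{equation}
and $\pi^t_{p,N}$ is the corresponding geodesic. On any compact subset of $\R^4_\uparrow$ these are defined for large $N$. We omit the index $t$ when it is $0$.

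A vertex $v=(i,k)$ has rescaled position $2^{-5/3}N^{-2/3}(i-k)$ and growth time $r(v)=k/N$. For an interval $B=[a,b]$ we set $B_N=\{v:a<r(v)\leq b\}$. If $s,\tau\in B$, then $\cL^t_N(p)$ depends only on the weights in $B_N$.

\subsubsection*{The directed landscape}
The directed landscape $\cL$ is a random continuous function on $\R^4_\uparrow$. We use the following facts. Convergence in distribution, uniformly on compact sets, means that this convergence holds a.s.\ in a suitable coupling.
\begin{itemize}
\item[(L1)] The restrictions of $\cL$ to intervals of growth times with disjoint interiors are independent. For $s<r<\tau$,
\begin{equation}\label{eqComp}
\cL(x,s;y,\tau)=\max_{z\in\R}\{\cL(x,s;z,r)+\cL(z,r;y,\tau)\}.
\end{equation}
For fixed $s<\tau$, the function $\cL(x,s;y,\tau)+(y-x)^2/(\tau-s)$ is a.s.\ bounded in absolute value by a multiple of a power of $\log(2+|x|+|y|)$. For $\theta>0$ the law of $\cL$ is invariant under
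\begin{equation}
(S_\theta\cL)(x,s;y,\tau)=\theta^{-1}\cL(\theta^2x,\theta^3s;\theta^2y,\theta^3\tau).
\end{equation}
See Section~10 of~\cite{DOV22}.
\item[(L2)] A geodesic for $p$ is a continuous $\pi:[s,\tau]\to\R$ from $x$ to $y$ along which $\cL$ is additive. A.s.\ geodesics exist for all $p$. For fixed $p$ the geodesic is a.s.\ unique, and we denote it by $\pi_p$. See Sections~12 and~13 of~\cite{DOV22}.
\item[(L3)] A.s.\ the following holds. If $p_j\to p$, if $\gamma_j$ is a geodesic for $p_j$, and if $p$ has a unique geodesic $\gamma$, then the Lebesgue measure of $\{r:\gamma_j(r)=\gamma(r)\}$ tends to $\tau-s$. See Lemma~3.3 of~\cite{DSV22}.
\item[(L4)] $\cL_N\to\cL$ in distribution, uniformly on compact sets. Jointly with this, for finitely many fixed $p$, the rescaled paths $\pi_{p,N}$ converge to the graphs of $\pi_p$ in Hausdorff distance. See~\cite{DV21}.
\end{itemize}

Let $\Id_\pi$ be the indicator function of the graph of a path $\pi$. For finite linear combinations $\alpha,\beta$ of such indicators and an interval $B$, set
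\begin{equation}
[\alpha,\beta]_B=\int_B\sum_{x\in\R}\alpha(x,r)\beta(x,r)\,dr,\qquad |\alpha|_B^2=[\alpha,\alpha]_B.
\end{equation}
Then $\Ov_B(\pi,\pi'):=[\Id_\pi,\Id_{\pi'}]_B$ is the \emph{overlap}, that is, the Lebesgue measure of $\{r\in B:\pi(r)=\pi'(r)\}$.

A \emph{cylinder function} is a random variable $F=f(\cL(p_1),\ldots,\cL(p_k))$, where $f$ is $C^2$ and bounded together with its first two derivatives. The set of cylinder functions is $\cC$, and $\cC_I$ consists of those whose growth times all lie in the interval $I$. We define
\begin{equation}\label{eqForm}
\nabla F=\sum_{i=1}^k\partial_if(\cL(p_1),\ldots,\cL(p_k))\,\Id_{\pi_{p_i}},\qquad \cE_B(F,G)=\E\,[\nabla F,\nabla G]_B.
\end{equation}
The index $B$ is dropped when $B=\R$, and for any bilinear form we abbreviate $\cE(F,F)$ by $\cE(F)$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2$ spaces of random variables.

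\subsection{Main results}
\subsubsection*{The limit process}
\begin{thm}\label{ThmProcess}
The form $\cE$ does not depend on the representation of the cylinder functions, and it is closable in $L^2(\cL)$. Let $A\geq0$ be the self-adjoint operator of its closure. There is a random continuous function $(t,p)\mapsto\cL^t(p)$ on $\R_+\times\R^4_\uparrow$, unique in law, such that $\cL^0$ is a directed landscape and $t\mapsto\cL^t$ is a stationary reversible Markov process with semigroup $e^{-tA}$.

The restrictions of this process to disjoint intervals of growth times are independent. For every $\theta>0$, the processes $(S_\theta\cL^{t/\theta})_{t\geq0}$ and $(\cL^t)_{t\geq0}$ have the same law.
\end{thm}
We call $(\cL^t)_{t\geq0}$ the \emph{dynamical directed landscape} and write $\pi_p^t$ for its geodesics.

\subsubsection*{Convergence of dynamical LPP}
\begin{thm}\label{ThmConv}
For each of the dynamics {\rm(R)} and {\rm(D)},
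\begin{equation}
\lim_{N\to\infty}\cL^t_N(p)=\cL^t(p)
\end{equation}
in distribution, uniformly on compact subsets of $\R_+\times\R^4_\uparrow$. Jointly with this, for finitely many fixed pairs $(t,p)$ and $(t',q)$, the rescaled geodesics converge and
\begin{equation}\label{eqOvConv}
\frac{1}{2N}\,\big|\pi^t_{p,N}\cap\pi^{t'}_{q,N}\big|\to\Ov(\pi^t_p,\pi^{t'}_q).
\end{equation}
\end{thm}

\subsubsection*{Covariance for generic initial profile}
We take the initial profiles of~\cite{FO19}. Let $\sigma\geq0$, and let $h(k)$, $k\in\Z$, be $\sigma$ times a two-sided random walk with $h(0)=0$, whose steps are differences of two independent exponential variables of mean $2$. The walk is independent of the weights and does not evolve. The value $\sigma=0$ gives the flat profile and $\sigma=1$ the stationary one. The droplet profile is $h(0)=0$ and $h=-\infty$ elsewhere.

For $z=(w,\tau)$ with $\tau>0$, let $E_z=(\tau N,\tau N)+w(2N)^{2/3}(1,-1)$, up to integer parts, and
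\begin{equation}
\chi^t_N(z)=c_N\Big(\max_k\big\{h(k)+L^t_{(k,-k)\to E_z}-\omega^t_{(k,-k)}\big\}-4\tau N\Big).
\end{equation}
The limiting height is
\begin{equation}\label{eqChi}
\chi^t(z)=\max_{x\in\R}\{\mathfrak h(x)+\cL^t(x,0;w,\tau)\}.
\end{equation}
Here $\mathfrak h$ is $\sqrt2\sigma$ times an independent two-sided standard Brownian motion. In the droplet case, $\chi^t(z)=\cL^t(0,0;w,\tau)$. Let $\gamma^t_z$ be the geodesic of $\cL^t$ from the maximizing point $(x,0)$ to $z$. It is a.s.\ unique, see Section~\ref{SecCov}.

\begin{thm}\label{ThmCov}
For each of these profiles, both dynamics, all $z,z'$ and all $t\geq0$,
\begin{equation}\label{eqCov}
\begin{aligned}
\lim_{N\to\infty}\Cov\big(\chi^0_N(z),\chi^t_N(z')\big)&=\Cov\big(\chi^0(z),\chi^t(z')\big)\\
&=\Cov\big(\chi^0(z),\chi^0(z')\big)-\int_0^t\E\Ov(\gamma^0_z,\gamma^u_{z'})\,du.
\end{aligned}
\end{equation}
The function $u\mapsto\E\Ov(\gamma^0_z,\gamma^u_z)$ is continuous on $\R_+$, completely monotone and strictly positive. As $t\to0$, independently of the profile and of $w$,
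\begin{equation}\label{eqSmallT}
\Var\big(\chi^t(w,\tau)-\chi^0(w,\tau)\big)=2\tau t\,(1+o(1)).
\end{equation}
\end{thm}
At $t=0$, (\ref{eqCov}) is the covariance studied in~\cite{FO19}.

\begin{remark}
The identification of the limit in Section~\ref{SecDyn} uses the model only through (L4), the independence of disjoint slabs, tightness, the convergence of forms (\ref{eqStatic}) and Proposition~\ref{PropThin}. Any reversible dynamics with these properties has the same limit. We do not verify them for Brownian LPP, so we do not claim that the limit points of~\cite{Bha26a} coincide with $(\cL^t)$, although we expect this up to a change of speed. We also do not study the behavior as $t\to\infty$.
\end{remark}

Throughout, $C$ and $c$ are positive constants that do not depend on $N$ and may change from line to line.

\section{Comparison with two stationary models}\label{SecStat}
For $\rho\in(0,1)$, let $X^\rho_x$ be the a.s.\ limit of $L_{a\to(x,0)}-L_{a\to(x-1,0)}$ as $a$ tends to infinity in the direction $-((1-\rho)^2,\rho^2)$. These Busemann increments depend only on the rows of index at most $0$, and they are i.i.d.\ with rate $1-\rho$. The analogous limits on the edges of any quadrant are the increments of a stationary LPP with density $\rho$ and bulk weights $\omega$, see Theorem~2.1 of~\cite{FS20}. For $\mu\in(0,1/4)$ we write $X^\pm$ for the increments with $\rho_\pm=\frac12\pm\mu$.

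\begin{lem}\label{LemQueue}
For integers $a<b$, the three families
\begin{equation}
(X^+_x)_{x\leq a},\qquad (X^-_x,X^+_x)_{a<x\leq b},\qquad (X^-_x)_{x>b}
\end{equation}
are independent. Moreover,
\begin{equation}\label{eqIdle}
\Pb\big(X^+_x\neq X^-_x\text{ for some }a<x\leq b\big)\leq C\mu\sqrt{b-a}.
\end{equation}
\end{lem}
\begin{proof}
By Theorem~3.2 of~\cite{FS20}, $X^-$ and $X^+$ are distributed as the service times and the inter-departure times of a stationary M/M/1 queue. This means that
\begin{equation}
X^+_x=X^-_x+(I_x-J_{x-1})^+,\qquad J_x=X^-_x+(J_{x-1}-I_x)^+,
\end{equation}
where the $I_x$ are i.i.d.\ exponential with rate $\frac12-\mu$ and independent of $X^-$, and $J_x$ is a function of $(I_y,X^-_y)_{y\leq x}$. By Burke's theorem (Appendix~B of~\cite{FS20}), $J_a$ is exponential with rate $2\mu$ and independent of $(X^+_x)_{x\leq a}$. The second family is a function of $J_a$ and $(I_x,X^-_x)_{a<x\leq b}$, which gives the independence.

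By looking at the first index $x>a$ with $X_x^+\neq X_x^-$, we see that the event in (\ref{eqIdle}) implies
\begin{equation}
J_a<\max_{a<x\leq b}\Big\{I_x+\sum_{a<y<x}(I_y-X^-_y)\Big\}.
\end{equation}
The right side is independent of $J_a$ and has mean at most $C(\sqrt{b-a}+\mu(b-a))$. This proves (\ref{eqIdle}) if $\mu\sqrt{b-a}\leq1$, and otherwise the bound is trivial.
\end{proof}

\begin{lem}\label{LemSandwich}
Let $n,\ell$ be integers with $n^{2/3}\leq\ell\leq cn$, and let $\mu=2\ell/n$. Outside an event of probability at most $Ce^{-c\ell/n^{2/3}}$,
\begin{equation}\label{eqSandwich}
X^-_x\leq L_{(i,-n)\to(x,0)}-L_{(i,-n)\to(x-1,0)}\leq X^+_x
\end{equation}
for all $|x|\leq5\ell$ and $|i+n|\leq3\ell$.
\end{lem}
\begin{proof}
By path crossing, the middle term is nondecreasing in $i$. For the upper bound it is thus enough to take $i=-n+3\ell$. Consider the stationary LPP of density $\rho_+$ with corner $(i-1,-n-1)$. Suppose that its maximizer to $(-5\ell-1,0)$ leaves the boundary from the horizontal axis. Then so do the maximizers to all points further right on row $0$, and the upper bound follows from the comparison lemma (Lemma~1 of~\cite{CP15}, Lemma~3.2 of~\cite{FO19}).

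We use the following exit point bound, from Section~3 of~\cite{EJS23}. Let the endpoint be at $(m_1,m_2)$ from the corner, with $m_1/m_2\in[\frac12,2]$. Let $\rho\in[\frac14,\frac34]$ and $\rho_0=\sqrt{m_2}/(\sqrt{m_1}+\sqrt{m_2})$. Then, except with probability $Ce^{-cm_2|\rho-\rho_0|^3}$, the exit is from the horizontal axis if $\rho>\rho_0$ and from the vertical axis if $\rho<\rho_0$.

In our case $(m_1,m_2)=(n-8\ell,n+1)$, so that $\rho_0=\frac12+\ell/n+\Or(\ell^2/n^2+1/n)$ and $\rho_+-\rho_0\geq\ell/(2n)$. The lower bound is obtained in the same way, with $i=-n-3\ell$ and $\rho_-$.
\end{proof}

\section{Stability of geodesics on small scales}\label{SecStab}

\subsection{Preliminaries and statement}
Let $-A^N_v$ be the generator of the dynamics at the site $v$. Its Dirichlet form is
\begin{equation}
\cE^N_v(\Phi,\Psi)=\begin{cases}\nu_N\,\E\Cov_v(\Phi,\Psi)&\text{for (R)},\\ \nu_N\,\E[\partial_v\Phi\,\partial_v\Psi]&\text{for (D)},\end{cases}
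\end{equation}
where $\Cov_v$ and $\partial_v$ are the covariance and the derivative with respect to $\omega_v$. The exponential law satisfies the Poincar\'e inequality with constant $4$. Hence, in both cases and for Lipschitz $\Phi$,
\begin{equation}\label{eqPoincare}
\cE^N_v(\Phi)\leq4\nu_N\,\E(\partial_v\Phi)^2.
\end{equation}

Fix $T<\infty$. A \emph{perturbation} is an environment $\omega'_v=\omega_v^{t_v}$, where the times $t_v\in[0,T]$ are deterministic. The pair $(\omega,\omega')$ is exchangeable, and its transition operator is $P=\exp(-\sum_vt_vA^N_v)$. Since $1-e^{-a}\leq a$,
\begin{equation}\label{eqEnergy}
\E(\Phi(\omega)-\Phi(\omega'))^2=2\langle\Phi,(1-P)\Phi\rangle\leq8\nu_N\sum_vt_v\,\E(\partial_v\Phi)^2.
\end{equation}
If $\Phi$ is the largest weight in some finite family of paths, then $\partial_v\Phi$ is the indicator that $v$ lies on the maximizer.

Fix $K<\infty$. A pair of endpoints is \emph{admissible} if their difference $(m_1,m_2)$ satisfies $N/K\leq m_1,m_2\leq KN$ and $|m_1-m_2|\leq KN^{2/3}$. For a lattice path $\pi$, let $(\pi(k),k)$ be its last vertex in row $k$.

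\begin{prop}\label{PropStab}
Fix two admissible pairs of endpoints. Let $\pi$ be the geodesic of the first pair in $\omega$. For each $k$ let $\omega^{(k)}$ be a perturbation, and let $\pi^{(k)}$ be the geodesic of the second pair in $\omega^{(k)}$. Then, for all $\delta>0$,
\begin{equation}
\sum_k\Pb\Big(0<|\pi(k)-\pi^{(k)}(k)|\leq\delta N^{2/3}\Big)\leq C\delta^{1/200}N.
\end{equation}
The sum is over the rows visited by both paths, and $C$ depends only on $K$ and $T$. By symmetry, the same holds with columns in place of rows.
\end{prop}

We may assume that $\delta$ is small. We treat each dyadic distance $d\in\{1,2,4,\ldots\}$ with $d\leq\delta N^{2/3}$ separately, and set
\begin{equation}
\lambda=(N^{2/3}/d)^{1/200},\quad n=\lceil\lambda^{30}d^{3/2}\rceil,\quad \ell=\lceil\lambda n^{2/3}\rceil,\quad\mu=2\ell/n.
\end{equation}
Then $\lambda$ is large and, up to bounded factors,
\begin{equation}\label{eqScales}
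N/n\asymp\lambda^{270},\quad \ell/d\asymp\lambda^{21},\quad\mu\sqrt d\asymp\lambda^{-9},\quad\nu_Nn/d\asymp\lambda^{-70}.
\end{equation}

\subsection{A local estimate}
For $u=(i,-n)$ and $v=(j,n+1)$ with $|i+n|\leq3\ell$ and $|j-n|\leq3\ell$, let
\begin{equation}
W_{u,v}(x)=L_{u\to(x,0)}+L_{(x,1)\to v},\qquad|x|\leq5\ell.
\end{equation}
Let $\cM(\omega)$ be the set of $x\in[-3\ell,3\ell]$ that maximize at least one of these functions.

\begin{lem}\label{LemLocal}
For any perturbation $\omega'$,
\begin{equation}\label{eqLocal}
\Pb\big(\exists\,x\in\cM(\omega),\ x'\in\cM(\omega'):\ d\leq|x-x'|<2d\big)\leq C\lambda^{-2}.
\end{equation}
\end{lem}
\begin{proof}
Let $\widetilde X^\pm$ be defined as $X^\pm$, for the environment rotated by $(i,k)\mapsto(-i,1-k)$. They depend on the rows of index at least $1$ and are therefore independent of $X^\pm$. Let $W^\pm$ be the random walks with increments
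\begin{equation}
\xi^\pm_x=W^\pm(x)-W^\pm(x-1)=X^\pm_x-\widetilde X^\mp_{1-x}.
\end{equation}
By Lemma~\ref{LemSandwich}, outside an event of probability $Ce^{-c\lambda}$,
\begin{equation}\label{eqSandwichW}
\xi^-_x\leq W_{u,v}(x)-W_{u,v}(x-1)\leq\xi^+_x
\end{equation}
for all $u,v$ as above and $-5\ell<x\leq5\ell$.

Consider the intervals $J=[a,b]$ with $a\in d\Z$ and $b=a+3d$ that meet $[-3\ell,3\ell]$. There are at most $C\lambda^{21}$ of them. The steps $\xi^\pm_x$ have exponential tails and mean $\Or(\mu)$. So, outside a further event of probability $Ce^{-c\lambda}$, both walks oscillate by at most $H=\lambda\sqrt d$ on each $J$. We discard these two events, both for $\omega$ and for $\omega'$.

\medskip\noindent(1) \emph{Near a maximizer, the two walks have the same increments.}
Call $J$ \emph{split} if it meets $\cM(\omega)$ and $\xi^+_y\neq\xi^-_y$ for some $a<y\leq b$. Let $m=\lfloor\mu^{-2}\rfloor$. By (\ref{eqScales}), $[a-m,b+m]\subset[-5\ell,5\ell]$.

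If $x\in J\cap\cM(\omega)$, then (\ref{eqSandwichW}) gives $W^-(y)\leq W^-(x)$ for $x\leq y\leq5\ell$ and $W^+(y)\leq W^+(x)$ for $-5\ell\leq y\leq x$. Therefore
\begin{equation}\label{eqStay}
\max_{a-m\leq y\leq a}\{W^+(y)-W^+(a)\}\leq H,\qquad\max_{b\leq y\leq b+m}\{W^-(y)-W^-(b)\}\leq H.
\end{equation}
By Lemma~\ref{LemQueue}, applied to $X^\pm$ and to $\widetilde X^\pm$, the families $(\xi^+_y)_{y\leq a}$, $(\xi^\pm_y)_{a<y\leq b}$ and $(\xi^-_y)_{y>b}$ are independent.

Each event in (\ref{eqStay}) involves $2m$ independent exponential variables with rates $\frac12\pm\mu$. If all rates were $\frac12$, the walk would be centered and the event would have probability at most $CH/\sqrt m$. The likelihood ratio between the two choices of rates has tenth moment at most $e^{Cm\mu^2}\leq C$. By H\"older's inequality, each event thus has probability at most $C(H\mu)^{9/10}$. Together with (\ref{eqIdle}), the probability that some $J$ is split is at most
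\begin{equation}
C\lambda^{21}(H\mu)^{9/5}\mu\sqrt d\leq C\lambda^{21-72/5-9}\leq C\lambda^{-2}.
\end{equation}
The same bound holds for $\omega'$.

\medskip\noindent(2) \emph{Near ties are rare.}
Suppose that no interval is split in either environment, and let $x,x'$ be as in (\ref{eqLocal}). They lie in a common interval $J=[a,b]$. Let $W=W_{(-n,-n),(n,n+1)}$, and let $W'$ be the same function for $\omega'$. On $J$, all the functions $W_{u,v}$ have the increments of $W^-$. Hence $x$ maximizes $W$ on $J$, and likewise $x'$ maximizes $W'$ on $J$.

Let $d_1=\max\{1,d/2\}$. There is $y\in d_1\Z$ such that $[y,y+d_1]$ lies between $x$ and $x'$. Define
\begin{equation}
\Delta(W)=\max_{[a,y]}W-\max_{[y+d_1,b]}W.
\end{equation}
Then $\Delta(W)\Delta(W')\leq0$, and consequently
\begin{equation}\label{eqTie}
|\Delta(W^-)|=|\Delta(W)|\leq|\Delta(W)-\Delta(W')|.
\end{equation}

Now fix $J$ and $y$. The variable $\Delta(W^-)$ is the sum of $W^-(y)-W^-(y+d_1)$ and of an independent term, so its density is at most $C/\sqrt d$. Each maximum in $\Delta(W)$ is the largest weight in a family of paths with at most $5n$ vertices. By (\ref{eqEnergy}) and (\ref{eqScales}),
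\begin{equation}
\E(\Delta(W)-\Delta(W'))^2\leq C\nu_Nn\leq C\lambda^{-70}d.
\end{equation}
Comparing both ends of (\ref{eqTie}) with $\lambda^{-23}\sqrt d$, we find that (\ref{eqTie}) has probability at most $C\lambda^{-23}+C\lambda^{-24}$. There are at most $C\lambda^{21}$ pairs $(J,y)$, and the lemma follows.
\end{proof}

\subsection{Summation along the geodesic}
Lemma~\ref{LemLocal} concerns a fixed window, whereas the geodesic chooses its windows. A path counting argument, of the kind used in~\cite{BSS14}, shows that it cannot choose many bad ones.

\begin{proof}[Proof of Proposition~\ref{PropStab}]
We may assume that $\pi$ starts at the origin. Call a path \emph{regular} if $i-k$ varies by at most $\ell$ over its vertices $(i,k)$ in any $4n$ consecutive rows. By Lemma~\ref{LemRegular} and (\ref{eqScales}), each of the paths $\pi$ and $\pi^{(k)}$ is regular except with probability $Ce^{-c\lambda}$.

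For $\zeta\in\Z$, let $\Omega(k,\zeta)$ be the event in (\ref{eqLocal}) for the pair $(\omega,\omega^{(k)})$, with the origin moved to $(k+\zeta\ell,k)$. It has probability at most $C\lambda^{-2}$. It depends only on the trajectories of the weights in the rows $k-n,\ldots,k+n+1$.

Set $\zeta(k)=\lfloor(\pi(k)-k)/\ell\rfloor$. Let $k$ be at distance more than $n+1$ from the first and last rows of both paths. Subpaths of geodesics are geodesics. So, if $\pi$ and $\pi^{(k)}$ are regular,
\begin{equation}\label{eqImplies}
d\leq|\pi(k)-\pi^{(k)}(k)|<2d\quad\text{implies}\quad\Omega(k,\zeta(k)).
\end{equation}

Fix $k_1\in[0,3n)$, and let $k_i=k_1+3n(i-1)$, $1\leq i\leq M$, be the rows of this progression visited by $\pi$. Here $M\asymp N/n$. The events $\Omega(k_i,\cdot)$ are independent for distinct $i$. If $\pi$ is regular, then the sequence $0,\zeta(k_1),\zeta(k_2),\ldots$ has steps of size at most $1$.

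There are at most $(eM/j)^j$ ways to choose indices $i_1<\cdots<i_j$. Given these, and with $i_0=0$, the values $\zeta(k_{i_1}),\ldots,\zeta(k_{i_j})$ can be chosen in at most $\prod_l3(i_l-i_{l-1})\leq(3M/j)^j$ ways. Hence
\begin{equation}
\Pb\big(\pi\text{ is regular and at least $j$ of the }\Omega(k_i,\zeta(k_i))\text{ occur}\big)\leq\Big(\frac{CM^2}{j^2\lambda^2}\Big)^j.
\end{equation}
This is at most $2^{-j}$ once $j$ exceeds a large multiple of $M/\lambda$. So, on the event that $\pi$ is regular, the expected number of such $i$ is at most $CM/\lambda$.

We sum over the $3n$ values of $k_1$. We then add the $\Or(n)$ rows excluded in (\ref{eqImplies}) and the contribution $CNe^{-c\lambda}$ of irregular paths. This gives
\begin{equation}
\sum_k\Pb\big(d\leq|\pi(k)-\pi^{(k)}(k)|<2d\big)\leq CN/\lambda=CN(d/N^{2/3})^{1/200}.
\end{equation}
It remains to sum over the dyadic $d\leq\delta N^{2/3}$.
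\end{proof}

\section{Convergence of the Dirichlet forms}\label{SecForms}

\subsection{Convergence of the overlaps}
For each $N$ let $\omega'$ be a perturbation, with rescaled passage times $\cL'_N$. By (L4), every sequence of $N$ has a subsequence along which $(\cL_N,\cL'_N)$ converges in distribution to a coupling $(\cL,\cL')$ of two directed landscapes. We then speak of a \emph{convergent perturbation}. The limiting geodesics are functions of the limiting landscapes, so the geodesics converge jointly with them. We may assume that the landscapes and the finitely many geodesics under consideration converge almost surely.

Fix $p,q\in\R^4_\uparrow$. Let $\pi_N$ be the geodesic for $p$ in $\omega$, and $\pi'_N$ the one for $q$ in $\omega'$. Denote their limits by $\pi$ and $\pi'$. The \emph{deficit} $D_q(v)$ of a vertex $v$ is the $\omega'$-weight of $\pi'_N$ minus the largest $\omega'$-weight of a path from $u_q$ to $v_q$ through $v$. It is $+\infty$ if there is no such path.

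Let $U_\e$ be the $\e$-neighborhood of the set formed by $\{r:\pi(r)=\pi'(r)\}$ and the four growth times of $p$ and $q$. Define
\begin{equation}
\begin{gathered}
V_N=\pi_N\cap\pi'_N,\qquad V_N^+=\{v\in\pi_N:D_q(v)\leq N^{1/6}\},\\
V_N^\e=\{v\in\pi_N:r(v)\in U_\e\}.
\end{gathered}
\end{equation}

\begin{lem}\label{LemOverlap}
For a convergent perturbation and $\e>0$, a.s.\ $V_N\subset V_N^+\subset V_N^\e$ for large $N$. Moreover,
\begin{equation}\label{eqVeps}
\lim_{\e\to0}\limsup_{N\to\infty}N^{-1}\E|V_N^\e\setminus V_N|=0.
\end{equation}
Consequently, $|V_N\cap B_N|/(2N)\to\Ov_B(\pi,\pi')$ in probability for every interval $B$.
\end{lem}
\begin{proof}
Write $q=(x,s;y,\tau)$ and consider, for $r\notin U_\e$ in the domains of both $\pi$ and $\pi'$, the function
\begin{equation}
\cL'(q)-\cL'(x,s;\pi(r),r)-\cL'(\pi(r),r;y,\tau).
\end{equation}
It is strictly positive, since $\pi'$ is the only geodesic for $q$. By continuity and compactness it is bounded away from $0$. Hence $c_ND_q$ is bounded away from $0$ on $\pi_N\setminus V_N^\e$ for large $N$, which gives the inclusions.

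Fix $\delta>0$. Let $\Omega_\e$ be the event that $|\pi-\pi'|\leq\delta$ at all common times within distance $\e$ of $\{\pi=\pi'\}$. Then $\Pb(\Omega_\e)\to1$ as $\e\to0$.

Apart from $\Or(\e N)$ vertices, each $v\in V_N^\e\setminus V_N$ has $r(v)$ at distance at least $\e$ from the four growth times. Such a vertex is the last vertex of $\pi_N$ in its row or in its column. Let $v'$ be the last vertex of $\pi'_N$ in that row or column. Then $v'\neq v$, and $r(v')-r(v)\to0$ uniformly. So on $\Omega_\e$ we have $|v-v'|\leq4\delta N^{2/3}$ for large $N$. By Proposition~\ref{PropStab}, for rows and for columns,
\begin{equation}
\limsup_{N\to\infty}N^{-1}\E|V_N^\e\setminus V_N|\leq C\big(\e+\Pb(\Omega_\e^c)+\delta^{1/200}\big).
\end{equation}
This proves (\ref{eqVeps}).

Finally, $U_\e$ is a finite union of intervals, and between growth times $r<r'$ the path $\pi_N$ has $2N(r'-r)+o(N)$ vertices. So $|V^\e_N\cap B_N|/(2N)$ tends to the measure of the part of $U_\e\cap B$ in the domain of $\pi$. As $\e\to0$, this measure decreases to $\Ov_B(\pi,\pi')$.
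\end{proof}

\subsection{The weights on a geodesic}
This subsection is needed only for the dynamics (R). Martin, Sly and Zhang~\cite{MSZ21} proved that the empirical distribution of the weights on the first $j$ vertices of the semi-infinite geodesic in direction $(1,1)$ converges a.s.\ as $j\to\infty$. The limit has density $(\frac14+\frac x2+\frac{x^2}8)e^{-x}$. Under this law, $\varphi(x)=1-e^{-x}$ has mean $\frac{23}{32}$. We transfer this law of large numbers to all portions of $\pi_{p,N}$.

\begin{lem}\label{LemLLN}
Let $v_1,v_2,\ldots$ be the vertices of $\pi_{p,N}$. Then, in probability,
\begin{equation}
\frac1N\max_j\Big|\sum_{i\leq j}\big(\varphi(\omega_{v_i})-\tfrac{23}{32}\big)\Big|\to0.
\end{equation}
\end{lem}
\begin{proof}
Fix $\eta>0$, and fix $K$ such that $\pi_{p,N}$ has at most $KN$ vertices. Call a path from $u_p$ \emph{balanced} if the above partial sums along it, for $j\leq KN$, are at most $\eta N$ in absolute value. The semi-infinite geodesic from $u_p$ in direction $(1,1)$ is balanced with probability tending to $1$.

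Write $v_p=(i_0,k)$. Let $b(v,v')=\lim_{m\to\infty}(L_{v\to(m,m)}-L_{v'\to(m,m)})$ be the Busemann function, and set $Y(i)=b((i,k+1),(i_0,k+1))$. The decrements $Y(i-1)-Y(i)$ are i.i.d.\ exponential with mean $2$, and independent of the rows up to $k$. The semi-infinite geodesic leaves row $k$ at the maximizer in
\begin{equation}\label{eqBuse}
b(u_p,(i_0,k+1))=\max_i\{L_{u_p\to(i,k)}+Y(i)\},
\end{equation}
see Section~2 of~\cite{FS20}. The left side has mean $2|v_p-u_p|_1+2$. Let $\Gamma\geq0$ be the difference between this maximum and the term $i=i_0$. By Proposition~\ref{PropPP}(a), $\E\Gamma\leq CN^{1/3}$.

Fix $\e>0$ and $\Lambda<\infty$, and let $m=\lfloor\e N^{2/3}\rfloor$. We define $\widehat Y$, with $\widehat Y(i_0)=0$, by modifying the decrements of $Y$. The $m$ decrements immediately to the right of $i_0$ are multiplied by $1+\Lambda N^{-1/3}$, and the $m$ decrements immediately to its left by $1-\Lambda N^{-1/3}$. Let $\hat\imath$ be the maximizer in (\ref{eqBuse}) with $\widehat Y$ in place of $Y$.

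The density of the law of $\widehat Y$ with respect to that of $Y$ has a second moment bounded in $N$. By Cauchy-Schwarz, the geodesic from $u_p$ to $(\hat\imath,k)$ is therefore balanced with probability tending to $1$. Also, with probability tending to $1$, we have $\widehat Y(i)\leq Y(i)-\Lambda\e N^{1/3}$ for all $|i-i_0|\geq m$. Thus
\begin{equation}
\limsup_{N\to\infty}\Pb(|\hat\imath-i_0|\geq m)\leq\limsup_{N\to\infty}\Pb(\Gamma\geq\Lambda\e N^{1/3})\leq\frac{C}{\Lambda\e}.
\end{equation}

Let $p_\pm$ be obtained from $p$ by shifting its final position by $\pm\e$. If $|\hat\imath-i_0|<m$, then both $\pi_{p,N}$ and the geodesic to $(\hat\imath,k)$ lie between $\pi_{p_-,N}$ and $\pi_{p_+,N}$. So they contain the common initial segment of these two paths. By Lemma~\ref{LemOverlap} with $\omega'=\omega$, and by (L3), this segment contains all but $\eta N$ vertices of $\pi_{p,N}$, with probability tending to $1$ as $N\to\infty$ and then $\e\to0$.

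When all these events occur, the partial sums along $\pi_{p,N}$ are at most $2\eta N$ in absolute value. We let $N\to\infty$, then $\Lambda\to\infty$, and then $\e\to0$.
\end{proof}

By Lemma~\ref{LemLLN}, the sum of $\varphi(\omega_v)-\frac{23}{32}$ over $V_N^\e\cap B_N$ is $o(N)$ in probability. With Lemma~\ref{LemOverlap} we conclude that, for any random sets with $V_N\subset\widetilde V_N\subset V_N^+$,
\begin{equation}\label{eqWeighted}
\frac1{2N}\sum_{v\in\widetilde V_N\cap B_N}\varphi(\omega_v)\to\frac{23}{32}\Ov_B(\pi,\pi')\quad\text{in probability}.
\end{equation}

\subsection{The limiting form}
For a cylinder function $F$ with a given representation, let $F_N$ be obtained by replacing $\cL$ with $\cL_N$. By (L4), $\langle F_N,G_N\rangle\to\langle F,G\rangle$. Let $A^N_B=\sum_{v\in B_N}A^N_v$, with Dirichlet form $\cE^N_B$, and let $A^N=\sum_vA^N_v$.

\begin{prop}\label{PropForms}
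Let $F,G\in\cC$ and let $B$ be an interval. For a convergent perturbation with transition operator $P$,
\begin{equation}\label{eqTwoTimeForm}
\cE^N_B(F_N,PG_N)\to\E\,[\nabla F(\cL),\nabla G(\cL')]_B.
\end{equation}
In particular, taking $\omega'=\omega$,
\begin{equation}\label{eqStatic}
\lim_{N\to\infty}\cE^N_B(F_N,G_N)=\cE_B(F,G).
\end{equation}
\end{prop}
\begin{proof}
Let $F$ be given by $f$ and the points $p_i$, and $G$ by $g$ and the points $q_j$. Then
\begin{equation}
\partial_vF_N=c_N\sum_i\partial_if\;\Id_{\{v\in\pi_{p_i,N}\}},
\end{equation}
and similarly for $G_N$.

Let $Z$ be the set of sites $v$ whose weight, during $[0,t_v]$, is resampled in case (R) or hits $0$ in case (D). The probability $\Pb(v\in Z\,|\,\omega)$ is a nonincreasing function of $\omega_v$ alone, while $\Id_{\{v\in\pi_{p_i,N}\}}$ is nondecreasing in $\omega_v$. Hence
\begin{equation}\label{eqZ}
\E|Z\cap\pi_{p_i,N}|\leq CN\sup_v\Pb(v\in Z)=o(N).
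\end{equation}

\medskip\noindent\emph{(a) Dynamics {\rm(D)}.} The derivative of a reflected Brownian motion with drift with respect to its starting point is $1$ until it hits $0$, and $0$ afterwards. Thus
\begin{equation}
\cE^N_B(F_N,PG_N)=\nu_N\sum_{v\in B_N}\E\big[\Id_{\{v\notin Z\}}\,\partial_vF_N(\omega)\,\partial_vG_N(\omega')\big].
\end{equation}
Here $\nu_Nc_N^2=1/(2N)$. By (\ref{eqZ}) we can drop the indicator. Then (\ref{eqTwoTimeForm}) follows from Lemma~\ref{LemOverlap} and bounded convergence.

\medskip\noindent\emph{(b) Dynamics {\rm(R)}.} Let $\xi,\xi'$ be independent exponential variables of mean one. For $0<x<y$ we have $\Cov(\Id_{\{\xi>x\}},\Id_{\{\xi>y\}})=\varphi(x)e^{-x}e^{-(y-x)}$. Integrating against $\alpha'\beta'$, for Lipschitz functions $\alpha,\beta$, gives
\begin{equation}
\Cov(\alpha(\xi),\beta(\xi))=\E\big[\varphi(\xi)\big(\alpha'(\xi)\beta'(\xi+\xi')+\alpha'(\xi+\xi')\beta'(\xi)\big)\big].
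\end{equation}
On $\{v\in Z\}$ the variable $G_N(\omega')$ does not depend on $\omega_v$, and on the complement $\omega'_v=\omega_v$. Let $e_v$ be the unit vector of the site $v$, and take $\xi'$ independent of the dynamics. Then
\begin{multline}\label{eqR}
\cE^N_B(F_N,PG_N)=\nu_N\sum_{v\in B_N}\E\Big[\Id_{\{v\notin Z\}}\Big(\varphi(\omega_v)\,\partial_vF_N(\omega)\,\partial_vG_N(\omega'+\xi'e_v)\\
+\varphi(\omega'_v)\,\partial_vF_N(\omega+\xi'e_v)\,\partial_vG_N(\omega')\Big)\Big].
\end{multline}
Raising $\omega'_v$ by $\xi'$ changes each passage time by at most $\xi'$. It puts $v$ on the geodesic for $q_j$ exactly when $D_{q_j}(v)<\xi'$. Hence
\begin{equation}
\partial_vG_N(\omega'+\xi'e_v)=c_N\sum_j\big(\partial_jg(\cL'_N)+\Or(c_N\xi')\big)\Id_{\{D_{q_j}(v)<\xi'\}}.
\end{equation}
With probability tending to $1$ we have $\xi'\leq N^{1/6}$. We can therefore use (\ref{eqWeighted}) for the sets $\{v\in\pi_{p_i,N}:D_{q_j}(v)<\xi'\}$. Now $\nu_Nc_N^2=\frac{16}{23}\cdot\frac1{2N}$ and $\frac{16}{23}\cdot\frac{23}{32}=\frac12$. By (\ref{eqZ}) and bounded convergence, the first term of (\ref{eqR}) contributes one half of the right side of (\ref{eqTwoTimeForm}). Exchanging the roles of $\omega$ and $\omega'$, the second term contributes the other half.
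\end{proof}

\subsection{Thin slabs}
For a compact interval $I$, let $\cP_m$ be its partition into $m$ intervals of equal length. For $F\in\cC_I$ and $B\in\cP_m$, set
\begin{equation}
Q^N_B(F)=\big\|A^N_B(1+A^N_B)^{-1/2}F_N\big\|^2.
\end{equation}
This quantity controls the error made in replacing $e^{-tA_B^N}$ by $1-tA_B^N$. The energies $\cE_B^N(F_N)$ add up to a quantity of order one. The next result says that the errors add up to a small quantity.

\begin{prop}\label{PropThin}
For every $F\in\cC_I$,
\begin{equation}
\eta_m(F):=\limsup_{N\to\infty}\sum_{B\in\cP_m}Q^N_B(F)\to0\quad\text{as }m\to\infty.
\end{equation}
\end{prop}
\begin{proof}
Let $\omega^B$ be the perturbation with $t_v=1$ on $B_N$ and $t_v=0$ elsewhere. Given $m$, choose a subsequence that attains the upper limit and along which all these perturbations converge. Denote the limits by $(\cL,\cL^B)$, and the geodesics of $\cL^B$ by $\pi^B_p$. By (\ref{eqEnergy}) and Fatou's lemma, for every $p$,
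\begin{equation}\label{eqClose}
\E(\cL(p)-\cL^B(p))^2\leq C|B|.
\end{equation}

Since $a^2/(1+a)\leq a(1-e^{-a})$, we have $Q_B^N(F)\leq\cE^N_B(F_N,(1-e^{-A^N_B})F_N)$. Proposition~\ref{PropForms} and (\ref{eqClose}) give
\begin{equation}\label{eqEta}
\begin{aligned}
\eta_m(F)&\leq\frac12\sum_{B\in\cP_m}\E\,|\nabla F(\cL)-\nabla F(\cL^B)|_B^2\\
&\leq C\sum_{B\in\cP_m}|B|^2+C\sum_i\sum_{B\in\cP_m}\int_B\Pb\big(\pi_{p_i}(r)\neq\pi^B_{p_i}(r)\big)\,dr,
\end{aligned}
\end{equation}
where the integrals are restricted to the domain of $\pi_{p_i}$. The first sum is $\Or(1/m)$.

Fix $p=p_i$ and $\delta>0$. We apply Proposition~\ref{PropStab} with $\omega^{(k)}=\omega^B$ for the rows $k$ of $B_N$. By the convergence of geodesics and Fatou's lemma,
\begin{equation}
\sum_{B\in\cP_m}\int_B\Pb\big(0<|\pi_p(r)-\pi^B_p(r)|\leq\delta\big)\,dr\leq C\delta^{1/200},
\end{equation}
with $C$ independent of $m$.

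Next, for fixed $r$, the position $\pi_p(r)$ is a measurable function of $\cL$. It is thus a limit in probability of cylinder functions. As $\cL^B$ and $\cL$ have the same law, (\ref{eqClose}) implies that $\max_{B\in\cP_m}\Pb(|\pi_p(r)-\pi_p^B(r)|>\delta)\to0$ as $m\to\infty$. By dominated convergence in $r$, (\ref{eqEta}) yields $\limsup_m\eta_m(F)\leq C\delta^{1/200}$. Finally we let $\delta\to0$.
\end{proof}

\section{Convergence of the dynamics}\label{SecDyn}
By Proposition~\ref{PropTight}, every sequence of $N$ has a subsequence along which $(\cL^t_N)_{t\geq0}$ converges to a continuous process $(\cL^t)_{t\geq0}$. We fix such a subsequence, take all limits in this section along it, and identify the limit process.

Set $Q_B(F)=\liminf_NQ^N_B(F)$, so that $\sum_{B\in\cP_m}Q_B(F)\leq\eta_m(F)$. By the spectral theorem and Cauchy-Schwarz,
\begin{equation}
\cE_B^N(F_N,G_N)^2\leq Q_B^N(F)\,\big\|(1+A_B^N)^{1/2}G_N\big\|^2.
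\end{equation}
Using (\ref{eqStatic}) we obtain, for $F\in\cC_I$, $G\in\cC$ and $B\in\cP_m$,
\begin{equation}\label{eqKey}
\cE_B(F,G)^2\leq Q_B(F)\big(\|G\|^2+\cE_B(G)\big).
\end{equation}

\subsection{Closability and factorization}
\begin{lem}\label{LemClosable}
The forms $\cE$ and $\cE_B$ do not depend on the representation of the cylinder functions, and $\cE$ is closable.
\end{lem}
\begin{proof}
Let $F\in\cC_I$. Then $\cE(F,G)=\sum_{B\in\cP_m}\cE_B(F,G)$, and (\ref{eqKey}) gives
\begin{equation}
\cE(F,G)^2\leq\eta_m(F)\big(m\|G\|^2+\cE(G)\big).
\end{equation}
Let $G_j$ be cylinder functions, with given representations, that are Cauchy for $\cE$ and satisfy $\|G_j\|\to0$. Letting $j\to\infty$ and then $m\to\infty$ shows that $\cE(F,G_j)\to0$ for every $F\in\cC$. Hence $\cE(G_i)=\lim_j\cE(G_i,G_i-G_j)$, and therefore $\cE(G_i)\leq\limsup_j\cE(G_i-G_j)$, which tends to $0$. This is closability.

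For a constant sequence, the same argument shows that any representation of $0$ has zero energy. Since $0\leq\cE_B\leq\cE$, all the forms are well defined.
\end{proof}

Let $H_I$ be the $L^2$ space of the landscape restricted to growth times in $I$. Let $A_I$ be the operator on $H_I$ of the closure of $(\cE,\cC_I)$. By (L1),
\begin{equation}
H_I=\bigotimes_{B\in\cP_m}H_B.
\end{equation}
We let an operator on $H_B$ act on $H_I$ as the identity on the other factors.

Let $\cD\subset\cC_I$ be the span of the products $\prod_BF_B$ with $F_B\in\cC_B$. It is a tensor product of form cores, and hence a form core for each $A_B$ and for $\sum_BA_B$. By the product rule and the independence of the slabs, $\|A_B^{1/2}F\|^2=\cE_B(F)$ for $F\in\cD$.

\begin{lem}\label{LemFactor}
The space $\cD$ is dense in $\cC_I$ for the norm $(\|F\|^2+\cE(F))^{1/2}$. Consequently, every $F\in\cC_I$ lies in the domain of $A_B^{1/2}$, with $\|A_B^{1/2}F\|^2=\cE_B(F)$, and
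\begin{equation}\label{eqFactor}
e^{-tA}\big|_{H_I}=e^{-tA_I}=\bigotimes_{B\in\cP_m}e^{-tA_B}.
\end{equation}
\end{lem}
\begin{proof}
Let $F=f(\cL(p_1),\ldots,\cL(p_k))\in\cC_I$. Suppose first that each $p_i$ has both growth times in a single slab. We multiply $f$ by a product of one-variable cutoff functions, and approximate $f$ in $C^1$ by polynomials on the support of this product. This shows that $F$ is in the closure of $\cD$.

In general, let $r_1<\cdots<r_l$ be the slab boundaries strictly between the growth times of $p=p_i$. By (\ref{eqComp}), $\cL(p)=\max_{y\in\R^l}\Sigma(y)$, where $\Sigma(y)$ is the sum of the $l+1$ passage times through the points $(y_1,r_1),\ldots,(y_l,r_l)$. Take finite sets $Y_j\subset\R^l$ increasing to a dense set, and replace $\cL(p)$ by
\begin{equation}\label{eqSoftmax}
\beta^{-1}\log\sum_{y\in Y_j}e^{\beta\Sigma(y)}.
\end{equation}
Doing so for every $p_i$ turns $F$ into a cylinder function of the first kind.

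As $\beta\to\infty$, (\ref{eqSoftmax}) tends to $\max_{Y_j}\Sigma$. Its gradient tends to an average of indicators of concatenated geodesics through the maximizers in $Y_j$. By (L1) and (L2), $\Sigma$ is continuous, tends to $-\infty$ at infinity, and has the unique maximizer $(\pi_p(r_1),\ldots,\pi_p(r_l))$. So the maximizers in $Y_j$ converge to this point as $j\to\infty$.

Each piece of $\pi_p$ is the unique geodesic between its endpoints. By (L3), the gradients therefore converge a.s.\ to $\Id_{\pi_p}$ in the norm $|\cdot|$. They are bounded in this norm, and so bounded convergence gives the density.

Since $\cE_B\leq\cE$, the identity $\|A_B^{1/2}F\|^2=\cE_B(F)$ extends from $\cD$ to $\cC_I$. The forms of $A_I$ and $\sum_BA_B$ agree on the common core $\cD$, which gives the second equality in (\ref{eqFactor}).

The argument does not use that the slabs have equal length. Hence $A_J$ extends $A_I$ whenever $J\supset I$. For $F$ in the domain of $A_I$ we thus have $\cE(F,G)=\langle A_IF,G\rangle$ for all $G\in\cC$. So $A$ extends $A_I$, which gives the first equality.
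\end{proof}

\subsection{Identification of the semigroup}
\begin{prop}\label{PropSemigroup}
For $F,G\in\cC$ and $t\geq0$,
\begin{equation}
\lim_{N\to\infty}\langle F_N,e^{-tA^N}G_N\rangle=\langle F,e^{-tA}G\rangle.
\end{equation}
\end{prop}
\begin{proof}
Let $F,G\in\cC_I$. For any interval $B$, define a self-adjoint contraction $T_B$ on $H_B$ by
\begin{equation}
\langle\Phi,T_B\Psi\rangle=\E[\Phi(\cL^0)\Psi(\cL^t)].
\end{equation}
The limit in the statement equals $\langle F,T_IG\rangle$. Distinct slabs evolve independently before the limit, hence also in the limit. Thus $T_I=\bigotimes_{B\in\cP_m}T_B$.

We also have, for $B\in\cP_m$ and $\Phi\in\cC_I$,
\begin{equation}\label{eqOneSlab}
\langle\Phi_N,e^{-tA^N_B}\Phi_N\rangle\to\langle\Phi,T_B\Phi\rangle.
\end{equation}
For $\Phi\in\cD$ this follows from independence. It extends to $\cC_I$ because $\cD$ is dense, the operators are contractions, and $\|\Phi_N-\Psi_N\|\to\|\Phi-\Psi\|$.

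\medskip\noindent(1) \emph{First order expansion on one slab.}
On the domain of $A_B^{1/2}$ in $H_I$, define the remainders
\begin{equation}
\begin{aligned}
R_B(\Phi,\Psi)&=t\langle A_B^{1/2}\Phi,A_B^{1/2}\Psi\rangle-\langle\Phi,(1-T_B)\Psi\rangle,\\
\widetilde R_B(\Phi,\Psi)&=t\langle A_B^{1/2}\Phi,A_B^{1/2}\Psi\rangle-\langle\Phi,(1-e^{-tA_B})\Psi\rangle.
\end{aligned}
\end{equation}
With $C_t=t^2+2t$, we have for all $a\geq0$
\begin{equation}\label{eqElementary}
0\leq ta-1+e^{-ta}\leq C_t\,\frac{a^2}{1+a}.
\end{equation}
We apply this to $A_B^N$ and pass to the limit with (\ref{eqStatic}), (\ref{eqOneSlab}) and Lemma~\ref{LemFactor}. The result is
\begin{equation}\label{eqRbound}
0\leq R_B(\Phi)\leq C_tQ_B(\Phi),\qquad\Phi\in\cC_I.
\end{equation}
Since $\cC_I$ is a form core for $A_B$, the form $R_B$ is nonnegative on its whole domain.

For the same reason, (\ref{eqKey}) extends to all $G$ in the domain of $A_B^{1/2}$. By duality this gives $\|A_B(1+A_B)^{-1/2}\Phi\|^2\leq Q_B(\Phi)$ for $\Phi\in\cC_I$. By (\ref{eqElementary}), the form $\widetilde R_B$ is then nonnegative and also satisfies (\ref{eqRbound}).

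\medskip\noindent(2) \emph{The other slabs do not increase the remainder.}
Let $K$ be a contraction acting on the factors other than $H_B$. Both $K$ and $K^*$ commute with $A_B$ and $T_B$. Hence
\begin{equation}
R_B(G)-R_B(KG)=R_B\big((1-K^*K)^{1/2}G\big)\geq0.
\end{equation}
By Cauchy-Schwarz, $|R_B(F,KG)|\leq C_t\sqrt{Q_B(F)Q_B(G)}$, and the same holds for $\widetilde R_B$. The first order terms cancel in the difference of the two remainders, so
\begin{equation}\label{eqSwap}
\begin{aligned}
|\langle F,(T_B-e^{-tA_B})KG\rangle|&=|R_B(F,KG)-\widetilde R_B(F,KG)|\\
&\leq2C_t\sqrt{Q_B(F)Q_B(G)}.
\end{aligned}
\end{equation}

\medskip\noindent(3) \emph{Exchanging the factors.}
By (\ref{eqFactor}) and telescoping,
\begin{equation}
T_I-e^{-tA_I}=\sum_{B\in\cP_m}(T_B-e^{-tA_B})K_B,\qquad K_B=\prod_{B'<B}T_{B'}\prod_{B'>B}e^{-tA_{B'}}.
\end{equation}
Summing (\ref{eqSwap}) over $B$ gives
\begin{equation}
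|\langle F,(T_I-e^{-tA})G\rangle|\leq2C_t\sqrt{\eta_m(F)\eta_m(G)}.
\end{equation}
The left side does not depend on $m$, and the right side tends to $0$ by Proposition~\ref{PropThin}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{ThmProcess} and~\ref{ThmConv}]
Closability is Lemma~\ref{LemClosable}. To treat several dynamical times we use strong convergence in varying Hilbert spaces, as in~\cite{KS03}. For $\Phi_N\in L^2(\omega)$ and $\Phi\in L^2(\cL)$, write $\Phi_N\leadsto\Phi$ if for every $\e>0$ there is $G\in\cC$ with
\begin{equation}
\|\Phi-G\|<\e\quad\text{and}\quad\limsup_{N\to\infty}\|\Phi_N-G_N\|<\e.
\end{equation}
If $\Phi_N\leadsto\Phi$, then $\E\Phi_N\to\E\Phi$, and $F_N\Phi_N\leadsto F\Phi$ for all $F\in\cC$.

For $G,G'\in\cC$, expanding the square and using Proposition~\ref{PropSemigroup} at the times $t$ and $2t$ gives
\begin{equation}
\|e^{-tA^N}G_N-G'_N\|^2\to\|e^{-tA}G-G'\|^2.
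\end{equation}
As $\cC$ is dense and the semigroups are contractions, $\Phi_N\leadsto\Phi$ therefore implies $e^{-tA^N}\Phi_N\leadsto e^{-tA}\Phi$. By induction and the Markov property of $\omega^t$, for $t_0<\cdots<t_k$ and $F_0,\ldots,F_k\in\cC$,
\begin{equation}\label{eqFdd}
\E\prod_{i=0}^kF_i(\cL^{t_i})=\E\Big[F_0\,e^{-(t_1-t_0)A}\big(F_1\cdots e^{-(t_k-t_{k-1})A}F_k\big)\Big].
\end{equation}

So $(\cL^t)$ is a stationary Markov process with semigroup $e^{-tA}$. It is reversible because $A$ is self-adjoint. Formula (\ref{eqFdd}) determines the law of a continuous process. Hence the limit depends neither on the subsequence nor on the choice between (R) and (D), and the whole sequence converges. The geodesics converge by (L4), and (\ref{eqOvConv}) follows from Lemma~\ref{LemOverlap} and stationarity.

The independence of disjoint slabs is inherited from the lattice. Finally, $S_\theta$ divides passage times by $\theta$ and growth times by $\theta^3$. By (\ref{eqForm}), $\cE(F\circ S_\theta)=\theta^{-2}\theta^3\cE(F)$. Thus $t\mapsto S_\theta\cL^t$ has semigroup $e^{-\theta tA}$, which is the scaling relation.
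\end{proof}

\section{Formula for the covariance}\label{SecCov}
\begin{proof}[Proof of Theorem~\ref{ThmCov}]
(1) \emph{Convergence.} Two estimates of~\cite{FO19} apply at each fixed dynamical time. First, the starting point of the maximizer, divided by $N^{2/3}$, is tight (part (b) of the proof of Lemma~5.2 there). Second, $\chi^t_N(z)$ has exponential tails, uniformly in $N$ (Appendices~A--D there).

The first estimate, Donsker's theorem and Theorem~\ref{ThmConv} give the joint convergence in distribution of $\chi^0_N(z)$ and $\chi^t_N(z')$. The second gives the uniform integrability of their squares. This proves the first equality in (\ref{eqCov}).

\medskip\noindent(2) \emph{The derivative for cylinder functions.} For $F\in\cC$, the convex functions $t\mapsto\langle F_N,e^{-tA^N}F_N\rangle$ converge to a function that is differentiable on $(0,\infty)$. So their derivatives converge there. By polarization and Proposition~\ref{PropForms} with all $t_v=t$,
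\begin{equation}\label{eqDerivative}
\langle A^{1/2}F,e^{-tA}A^{1/2}G\rangle=\E\,[\nabla F(\cL^0),\nabla G(\cL^t)]
\end{equation}
for $F,G\in\cC$ and $t>0$. For $t=0$ this is the definition of $A$.

\medskip\noindent(3) \emph{Extension to the heights.} We condition on $\mathfrak h$. For fixed $r<\tau$, the process $x\mapsto\cL(x,r;w,\tau)$ is a rescaled parabolic Airy$_2$ process, independent of the landscape before time $r$. Its increments on compact intervals are absolutely continuous with respect to Brownian motion~\cite{CH14}. Its sum with an independent continuous function thus a.s.\ has at most one maximizer. Applying this at $r=0$ and at all rational $r\in(0,\tau)$ shows that the maximizer in (\ref{eqChi}) and the geodesic $\gamma_z$ are a.s.\ unique.

We approximate $\chi(z)$ by maxima over finite sets of points $x$, smoothed as in (\ref{eqSoftmax}) and truncated so as to be bounded. These cylinder functions converge to $\chi(z)$ in $L^2$. As in the proof of Lemma~\ref{LemFactor}, their gradients converge to $\Id_{\gamma_z}$ in mean square. So $\chi(z)$ is in the domain of $A^{1/2}$, and (\ref{eqDerivative}) becomes
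\begin{equation}\label{eqChiDerivative}
\langle A^{1/2}\chi(z),e^{-uA}A^{1/2}\chi(z')\rangle=\E\big[\Ov(\gamma^0_z,\gamma^u_{z'})\,\big|\,\mathfrak h\big].
\end{equation}
The integral of the left side over $u\in[0,t]$ is $\langle\chi(z),(1-e^{-tA})\chi(z')\rangle$. Averaging over $\mathfrak h$ gives the second equality in (\ref{eqCov}).

For $z=z'$, the left side of (\ref{eqChiDerivative}) is the Laplace transform of a measure on $\R_+$ of total mass $\Ov(\gamma_z,\gamma_z)=\tau$. This remains true after averaging over $\mathfrak h$. Continuity, complete monotonicity and strict positivity follow. Finally,
\begin{equation}
\Var(\chi^t(z)-\chi^0(z))=2\int_0^t\E\Ov(\gamma_z^0,\gamma_z^u)\,du,
\end{equation}
which gives (\ref{eqSmallT}).
\end{proof}

\appendix
\section{Bounds on point-to-point geodesics}
The \emph{chord} of a path is the segment joining its endpoints.
\begin{prop}\label{PropPP}
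Uniformly for $m_1/m_2\in[\frac12,2]$, the following hold.\\
(a) $\E L_{(0,0)\to(m_1,m_2)}\geq(\sqrt{m_1}+\sqrt{m_2})^2-Cm_2^{1/3}$.\\
(b) For $\lambda\geq1$, the geodesic from $(0,0)$ to $(m_1,m_2)$ stays within distance $\lambda m_2^{2/3}$ of its chord, except with probability $Ce^{-c\lambda}$.
\end{prop}
Part (a) follows from the lower tail bound of~\cite{LR10}. Part (b) goes back to Theorem~11.1 of~\cite{BSS14}; for uniformity in the slope see Appendix~C of~\cite{BGZ21}. The next lemma follows by a standard chaining argument.

\begin{lem}\label{LemRegular}
Let $\pi$ be the geodesic of an admissible pair with difference $(m_1,m_2)$. Let $n\leq m_2$ and $1\leq\lambda\leq n^{1/6}$. Outside an event of probability $C(N/n)^3e^{-c\lambda}$, the quantity $i-k$ varies by at most $\lambda n^{2/3}$ over the vertices $(i,k)$ of $\pi$ in any $4n$ consecutive rows.
\end{lem}
\begin{proof}
We may assume that $\pi$ starts at the origin and that $\lambda$ is large. Put $\lambda'=\lambda/C_0$, with $C_0$ to be chosen. Bisect the range of rows repeatedly. Level $j$ consists of $2^j$ intervals of length $n_j+\Or(1)$, where $n_j=2^{-j}m_2$, and consecutive intervals share a row. We stop at the last level with $n_j\geq n$. Mark the points $(i,k)$ with $i-k\in\lceil n^{2/3}\rceil\Z$ and $|i-k|\leq\lambda N^{2/3}$.

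By Proposition~\ref{PropPP}(b) and a union bound, the following two properties hold outside an event of probability $C\lambda^2(N/n)^{7/3}e^{-c\lambda'}$.
\begin{itemize}
\item The path $\pi$ stays within $\lambda'N^{2/3}$ of its chord.
\item Every geodesic with slope in $[\frac12,2]$, joining marked points in the first and last rows of an interval of level $j$, stays within $\lambda'n_j^{2/3}$ of its chord.
\end{itemize}

Let $D_j$ be the largest oscillation of $i-k$ on a piece of $\pi$ of level $j$. Then $D_0\leq C\lambda'n_0^{2/3}$. Suppose that $D_j\leq\lambda n_j^{2/3}$. Since $\lambda\leq n^{1/6}$, the pieces of level $j$ have slopes close to $1$. By planarity and uniqueness of geodesics, each piece lies between the geodesics joining the marked points immediately to the left and immediately to the right of its endpoints. So it stays within $C\lambda'n_j^{2/3}$ of its own chord. Therefore
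\begin{equation}
D_{j+1}\leq\tfrac35D_j+C\lambda'n_j^{2/3}.
\end{equation}
As $\frac35\cdot2^{2/3}<1$, induction gives $D_j\leq C_1\lambda'n_j^{2/3}$ with $C_1$ independent of $C_0$, provided $C_0\geq C_1$. Any $4n$ consecutive rows are covered by six intervals of the last level. It remains to choose $C_0$ large enough.
\end{proof}

\section{Bounds on the modulus of continuity}
\begin{prop}\label{PropTight}
For both dynamics, every sequence of $N$ has a subsequence along which $\cL_N^t(p)$ converges in distribution, uniformly on compact subsets of $\R_+\times\R^4_\uparrow$, to a continuous limit.
\end{prop}
\begin{proof}
The one-point laws are tight by (L4). It is enough to prove asymptotic equicontinuity in $p$, uniformly over $t\leq T$, and asymptotic equicontinuity in $t$ for each fixed $p$.

\medskip\noindent(1) \emph{Continuity in $p$.} Let $M_\delta$ be the supremum of $|\cL_N(p)-\cL_N(q)|$ over $p,q$ in a given compact set with $|p-q|\leq\delta$. Set $\Phi=\min\{(M_\delta-\e)^+,\e\}$. All paths involved have at most $CN$ vertices, so
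\begin{equation}
\sum_v(\partial_v\Phi)^2\leq Cc_N^2N\,\Id_{\{M_\delta>\e\}}\quad\text{a.s.}
\end{equation}
By (\ref{eqPoincare}), $\sum_v\cE^N_v(\Phi)\leq C\,\Pb(M_\delta>\e)$. The maximal inequality for stationary reversible processes~\cite{KV86} states that
\begin{equation}
\Pb\Big(\sup_{t\leq T}|\Phi(\omega^t)|\geq\e\Big)\leq\frac C\e\Big(\|\Phi\|^2+T\sum_v\cE^N_v(\Phi)\Big)^{1/2}.
\end{equation}
Hence $\Pb(\sup_{t\leq T}M_\delta(\omega^t)\geq2\e)\leq C(\e,T)\,\Pb(M_\delta>\e)^{1/2}$. By (L4), this tends to $0$ as $N\to\infty$ and then $\delta\to0$.

\medskip\noindent(2) \emph{Continuity in $t$.} Fix $p$ and write $X_t=\cL^t_N(p)$.

For (D) we use the forward-backward martingale decomposition (Section~5.7 of~\cite{FOT11}). It expresses $X_t-X_0$ as half the difference of the terminal values of two continuous martingales. Each has quadratic variation $2\nu_Nc_N^2|\pi_{p,N}|\,t\leq Ct$. So $\E(X_t-X_0)^4\leq Ct^2$, and Kolmogorov's criterion applies.

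For (R), let $Z$ be the set of sites resampled by time $t$. Given $Z$ and the weights outside $Z$, the variables $X_0$ and $X_t$ are independent and identically distributed. For a centered Lipschitz function $f$ of independent exponential variables, the Poincar\'e inequality applied to $f$ and to $f^2$ gives $\E f^4\leq C\,\E(\sum_v(\partial_vf)^2)^2$. Since $Z$ is independent of $\pi_{p,N}$,
\begin{equation}
\E(X_t-X_0)^4\leq Cc_N^4\,\E|Z\cap\pi_{p,N}|^2\leq C(t^2+tN^{-2/3}).
\end{equation}
So the largest increment of $X$ over the dyadic intervals of length $2^{-j}$ in $[0,T]$ has $L^4$ norm at most $C(2^{-j/4}+N^{-1/6})$.

Let $j_1=\lceil5\log_2N\rceil$. Only $\Or(N^2)$ sites matter. With probability tending to $1$, no dyadic interval of length $2^{-j_1}$ therefore contains two updates. Then every value of $X$ is also taken at a neighboring point of $2^{-j_1}\Z$. On this event, chaining bounds the oscillation of $X$ over time differences up to $2^{-j}$ by a variable with $L^4$ norm at most $C(2^{-j/4}+N^{-1/6}\log N)$. This tends to $0$ as $N\to\infty$ and then $j\to\infty$.
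\end{proof}

\end{document}
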